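# Exact tails and the limiting path measure for mutually intersecting Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the upper tail of the intersection local time of $p$ independent Brownian motions in $\mathbb R^d$ up to a factor $1+o(1)$, in every case in which the paths intersect. Conditioned on a large intersection local time, the paths converge in total variation to an explicit mixture of ground-state diffusions. We deduce exact partition function asymptotics and the infinite-time limit of the Gibbs measures with Dirac interaction. Earlier results were on the logarithmic scale and described the occupation measures only modulo translations.

## 1. Introduction

Fix integers $d\ge1$ and $p\ge2$ with $d(p-1)<2p$. Under $\mathbb P_x$, let $B^1,\dots,B^p$ be independent standard Brownian motions in $\mathbb R^d$ started at $x=(x_1,\dots,x_p)$. Put $\ell^i_t=\int_0^t\delta_{B^i_s}\,ds$ and $L_t^i=\ell_t^i/t$. Write $G_s$ for the heat kernel and for convolution with it. The intersection measure and the intersection local time are
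$$\mathcal I_t(dy)=\lim_{\varepsilon\to0}\prod_{i=1}^p(G_\varepsilon\ell_t^i)(y)\,dy,\qquad \alpha_t=\mathcal I_t(\mathbb R^d).$$

### Previous results

- Chen [6] computed $\lim t^{-1}\log\mathbb P(\alpha_t\ge t^p)$ in terms of the Gagliardo–Nirenberg constant.
- König and Mukherjee [9] proved a large deviation principle (LDP) for $t^{-p}\mathcal I_t$ in bounded domains. Mori [12] treated unbounded domains.
- Mukherjee [13] extended the compactification of Mukherjee and Varadhan [14] to pairs of paths. He used it to study $\mathcal I_t$ and the associated Gibbs measure for $(d,p)=(3,2)$.
- The strongest results I know are due to Park [15]. For all admissible $(d,p)$, Park proves LDPs under the conditioned and the Gibbs measures. It follows that the occupation measures converge, **modulo a common translation**, to the square of a Gagliardo–Nirenberg optimizer.

These results determine probabilities and partition functions up to a factor $e^{o(t)}$. They do not identify the law of the translation or a limit of the path measure. We do all three here.

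A path limit is known for one path with Coulomb self-interaction [3]. Sharp asymptotics under additive constraints were obtained recently in [4, 16].

### The ground state

Let $Q$ be the unique positive radial $H^1$ solution of $\frac12\Delta Q-Q+Q^{2p-1}=0$. Set
$$\theta=\frac{d(p-1)}{2p},\quad M=\int Q^2,\quad \rho=\frac{Q^2}{M},\quad V=Q^{2p-2},\quad b=\int\rho^p,\quad \kappa=\frac{p\theta}{1-\theta},$$
and let $I(f)=\frac12\|\nabla\sqrt f\|_2^2$. We use the following known facts ([11], [17], [5, §§1–2.1]).

**(Q1)** $Q$ is smooth and strictly decreasing in $|y|$, and it decays exponentially together with its derivatives. The Pohozaev identities give $\langle V,\rho\rangle=1/(1-\theta)$ and $I(\rho)=\kappa/p$.

**(Q2)** For $f\ge0$ we have $\|f\|_p\le b^{1/p}(pI(f)/\kappa)^\theta\|f\|_1^{1-\theta}$. If $\|f\|_1=1$ and $I(f)=\kappa/p$, equality holds only for translates of $\rho$.

**(Q3)** The operator $L_+=1-\frac12\Delta-(2p-1)V$ has exactly one negative eigenvalue. Its kernel is spanned by $\partial_1Q,\dots,\partial_dQ$.

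The operator $(1-\frac12\Delta)^{-1}V$ is compact, positive and injective on $H^1$ with the form of $1-\frac12\Delta$. It therefore has an orthogonal basis of eigenfunctions $e_j$, which we normalize by $\int Ve_je_k=\delta_{jk}$. By (Q3) the eigenvalues satisfy
$$\lambda_0=1,\qquad \lambda_1=\dots=\lambda_d=\frac1{2p-1}>\lambda_{d+1}\ge\dots>0,$$
with $e_0$ and $e_1,\dots,e_d$ positive multiples of $Q$ and $\partial_1Q,\dots,\partial_dQ$. Since $d\le3$, the kernel of $(1-\frac12\Delta)^{-1}$ is square integrable, so $\sum\lambda_j^2<\infty$. Define
$$h=p\int\partial_1V\,\partial_1\rho,\qquad J=\langle Q,(1-\tfrac12\Delta+V)^{-1}Q\rangle,\qquad D=\prod_{j>d}\frac{(1-(2p-1)\lambda_j)(1+\lambda_j)^{p-1}}{(1-\lambda_j)^p}.$$
The factors of $D$ are positive and equal $1+O(\lambda_j^2)$, so $0<D<\infty$. Finally, let
$$C_*=\Big(\frac{\|Q\|_1}{M}\Big)^{p}\Big(\frac h{2\pi}\Big)^{d/2}\frac{1-\theta}{\sqrt{2\pi p\theta D}}\left[\frac{(1-\theta)M}{2J}\Big(\frac{p-1}{p}\Big)^d\right]^{(p-1)/2},$$
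$$\Psi(x)=\int_{\mathbb R^d}\prod_iQ(x_i-a)\,da,\qquad \mathcal E_t=\{\alpha_t\ge bt^p\}.$$
By Brownian scaling, the choice of the threshold $b$ loses no generality.

### New results

**Theorem 1 (exact tail).** For every $x$, as $t\to\infty$,
$$\mathbb P_x(\mathcal E_t)\sim C_*\Psi(x)\,t^{(d-1)/2}e^{-\kappa t}.$$
In particular, with $C_0=C_*\int Q^p$ and $u\to\infty$,
$$\mathbb P_0(\alpha_1\ge u)\sim C_0\,(u/b)^{\frac{d-1}{d(p-1)}}\exp\Big\{-\kappa\,(u/b)^{\frac2{d(p-1)}}\Big\}.$$

Let $\mathbb P_x^a$ be the law of $p$ independent diffusions $dX^i=dB^i+\nabla\log Q(X^i-a)\,ds$ started at $x$. Put
$$\pi_x(da)=\Psi(x)^{-1}\prod_iQ(x_i-a)\,da,\qquad \mathbb P_x^\infty=\int\mathbb P^a_x\,\pi_x(da).$$
Let $\hat a_t$ be a measurable maximizer of $F(a)=\sum_i\langle V(\cdot-a),L^i_t\rangle$. Define the overshoot $O_t=(M/t)^{p-1}(\alpha_t-bt^p)$.

**Theorem 2 (conditioned paths).**

1. If $\tau_t=o(t)$, the total variation distance between $\mathbb P_x(\cdot\mid\mathcal E_t)$ and $\mathbb P_x^\infty$ on the time interval $[0,\tau_t]$ tends to $0$.
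2. Under $\mathbb P_x(\cdot\mid\mathcal E_t)$, with the weak topology on measures,
$$(\hat a_t,\,O_t,\,L^1_t,\dots,L^p_t,\,t^{-p}\mathcal I_t)\Rightarrow\big(a,\,O,\,\rho(\cdot-a),\dots,\rho(\cdot-a),\,\rho^p(\cdot-a)\big).$$
Here $a\sim\pi_x$, and $O$ is an independent exponential variable of mean one.

**Corollary 3 (Gibbs measures).** For $\beta,\gamma>0$ let
$$d\widehat{\mathbb P}_t=\mathcal Z_t^{-1}\exp\{\beta t(t^{-p}\alpha_t)^\gamma\}\,d\mathbb P_0,\qquad \nu=\gamma p\theta.$$

1. Suppose $\nu<1$, and put $\omega_*=(\beta b^\gamma\nu/\kappa)^{1/(1-\nu)}$. Then
$$\mathcal Z_t\sim C_0\sqrt{\frac{2\pi\kappa}{1-\nu}}\;(\omega_*t)^{d/2}\exp\Big\{\frac{1-\nu}{\nu}\kappa\omega_*t\Big\}.$$
On each bounded time interval, $\widehat{\mathbb P}_t$ converges in total variation to the law of $(\omega_*^{-1/2}X_{\omega_*s})_{s\ge0}$, where $X\sim\mathbb P_0^\infty$.
2. Suppose $\nu=1$. Then $\mathcal Z_t$ does not depend on $t$, and it is finite if and only if $\beta<\beta_c=\kappa b^{-\gamma}$. As $\beta\uparrow\beta_c$,
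$$\mathcal Z_t\sim C_0\,\Gamma\big(\tfrac{d+1}2\big)\,\kappa^{(1-d)/2}(1-\beta/\beta_c)^{-(d+1)/2}.$$

For $\nu>1$ one has $\mathcal Z_t=\infty$, already by [6]. This includes the weight $e^{\alpha_t/t}$ in $\mathbb R^3$ used in Theorem 3.2 of the arXiv version of [13], for which $\nu=3/2$. That weight therefore has to be modified. Part 1 covers the whole subcritical range, which is the range considered in [15].

### Method

We follow the general scheme of precise Laplace approximation [1, 2, 10], and we handle translations by a collective coordinate, as in [7]. That scheme is designed for smooth functionals of the occupation measure, whereas $\alpha_t$ is not even continuous.

The main new ingredient is Lemma 6, a cluster expansion for the moment densities of the centred occupation measure. It controls both the singularity and the region near spatial infinity on the central limit scale. The use of $L^p$ norms of moment densities comes from Le Gall's moment formula and from [9, 12].

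Constants $C,c>0$ may change from line to line, and $t$ is always large.

## 2. The Feynman–Kac semigroup

Let $\psi=\sqrt\rho$ and $H=\frac12\Delta+V-1$, so that $H\psi=0$. For one path started at $y$, define the finite measure
$$d\mu_y^t=e^{\int_0^t(V(B_s)-1)\,ds}\,d\mathbb P_y,$$
and put $\zeta_t=\ell_t-t\rho$. For bounded complex $f$ let $T_t^f=e^{t(H+f)}$, with kernel defined through Brownian bridges. Write $T_t=T_t^0$ and
$$\Pi(y,z)=\psi(y)\psi(z),\qquad K_s=T_s-\Pi,\qquad \sigma^2(f)=2\int_0^\infty\langle f\psi,K_sf\psi\rangle\,ds.$$
The pairing is bilinear. For real $f$, we have $\sigma^2(f)>0$ unless $f$ is a.e. constant.

For a kernel $K$ put $|K|_r=\sup_y\|K(y,\cdot)\|_r$. Thus $|K|_1$ is its operator norm on bounded functions.

**Lemma 4.**

(a) $|K_s|_1\le Ce^{-cs}$ and $|K_s|_p\le Cs^{-\theta}e^{-cs}$ for all $s>0$.

(b) For $\|f\|_\infty$ small, there are $\Lambda(f)$ and $\Pi_f$, analytic in $f$, with $\Pi_0=\Pi$ and
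$$|e^{-t\Lambda(f)}T_t^f-\Pi_f|_1\le Ce^{-ct},\qquad \Lambda(f)=\langle f,\rho\rangle+\tfrac12\sigma^2(f)+O(\|f\|_\infty^3).$$
For small real $f$ and $\xi$, we have $\operatorname{Re}\Lambda(f+\mathrm i\xi V)\le\Lambda(f)-c\xi^2$.

(c) For $\xi$ in a compact subset of $\mathbb R\setminus\{0\}$ and sufficiently small real $f$, we have $|T_t^{\mathrm i\xi V+\mathrm if}|_1\le Ce^{-ct}$.

*Proof.* (a) For $s\le2$, use $T_s(y,z)\le e^{Cs}G_s(y-z)$ and $\|G_s\|_p=Cs^{-\theta}$.

The essential spectrum of $H$ is $(-\infty,-1]$ and $\psi>0$, so $H$ has a spectral gap in $L^2$. For $s\ge2$, the identity $K_s=T_1K_{s-2}T_1$ then gives $\sup|K_s(y,z)|\le Ce^{-cs}$. Use this bound on $|y-z|\le s^2$. Elsewhere use $|K_s(y,z)|\le e^{Cs}G_s(y-z)+Ce^{-c|y-z|}$. This proves the $L^1$ bound, and interpolation gives the $L^p$ bound.

(b) By (a), the operator $T_1$ on bounded functions has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disc. Apply analytic perturbation theory [8, Ch. VII] to $T_1^f$.

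Since $T_1^f$ maps $L^2$ to $L^\infty$, the perturbed eigenvector is the $L^2$ eigenfunction of $H+f$. Its eigenvalue $\Lambda(f)$ is real for real $f$ and has the stated second-order expansion. The last claim follows from Taylor's formula in $\xi$ and $\sigma^2(V)>0$.

(c) We first show that $T_1^{\mathrm i\xi V}$ has $L^2$ norm less than one. Otherwise there are unit vectors $g_n$ with $\|T_1^{\mathrm i\xi V}g_n\|_2\to1$. Since $|T_1^{\mathrm i\xi V}(y,z)|\le T_1(y,z)$, the spectral gap forces $|g_n|\to\psi$. The two kernels then have equal modulus a.e.

This means that $\exp(\mathrm i\xi\int_0^1V(B_s)ds)$ is a.s. constant under some Brownian bridge. That is impossible, because the bridge has full support and $V$ is continuous and nonconstant.

The $L^2$ norm is continuous in the potential, so it is uniformly below one in the stated range. Conclude as in (a). ∎

## 3. Moment estimates

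Consider a random signed measure $\chi$ of bounded total variation, defined on a finite measure space. Call it *admissible* if each $m_k(\chi)=\mathbb E\chi^{\otimes k}$ has a density in $L^p(\mathbb R^{dk})$.

Under Wiener measure started at $y_0$,
$$m_k(\ell_t)=k!\operatorname{Sym}\int_{s_1+\dots+s_k\le t}\prod_{j=1}^kG_{s_j}(y_j-y_{j-1})\,ds,\qquad \|m_k(\ell_t)\|_p\le k!\,e^tC^k. \tag{1}$$
Here Sym averages over permutations. The bound follows by inserting $e^{t-\sum s_j}\ge1$ and using $\theta<1$. By domination, occupation measures of subintervals and their centred versions are admissible, also under $\mu_y^t$.

Let $A_N$ average over the dyadic cubes of side $2^{-N}$ in $[-2^N,2^N)^d$, and vanish outside this box. It is a finite-rank contraction of $L^p$, it acts on measures too, and $A_N\to1$ strongly.

**Lemma 5.** Let $\chi_1,\dots,\chi_p$ be admissible and defined on different factors of a product space. Then $[\chi_1,\dots,\chi_p]=\lim_N\int\prod_iA_N\chi_i$ exists in $L^2$ and is multilinear. For even $k$,
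$$\mathbb E[\chi_1,\dots,\chi_p]^k\le\prod_i\|m_k(\chi_i)\|_p.$$
Moreover, $\langle\varphi,\mathcal I_t\rangle=[\varphi\ell_t^1,\ell_t^2,\dots,\ell^p_t]$ for bounded continuous $\varphi$.

*Proof.* Put $X_N=\int\prod_iA_N\chi_i$. By Hölder's inequality,
$$\mathbb EX_NX_{N'}=\int\prod_i(A_N\otimes A_{N'})m_2(\chi_i)\longrightarrow\int\prod_im_2(\chi_i),$$
so $(X_N)$ is Cauchy. Only strong convergence on $L^p$ was used. The same computation therefore shows that mollifying with $G_\varepsilon$, with or without the factor $\varphi$, gives the same limit. Finally, apply Hölder and Fatou to $\mathbb EX_N^k=\int\prod_iA_N^{\otimes k}m_k(\chi_i)$. ∎

**Lemma 6.** There is $C$ with the following property. For each $\varepsilon\in(0,1]$ there are $N_\varepsilon$ and $\delta_\varepsilon>0$ such that, under $\mu_y^t$,
$$\|m_k(\zeta_t)\|_p\le(C\sqrt{kt})^k,\qquad \|m_k((1-A_N)\zeta_t)\|_p\le(C\varepsilon\sqrt{kt})^k$$
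for all $y$, all $N\ge N_\varepsilon$ and $1\le k\le\delta_\varepsilon t$.

*Proof.* For a kernel $K$ and a bounded map $g:\mathbb R^d\to L^p(\mathbb R^{dn})$, define $K\circ g:\mathbb R^d\to L^p(\mathbb R^{d(n+1)})$ by
$$(K\circ g)(y)(z,\cdot)=K(y,z)g(z)-\rho(z)\int K(y,z')g(z')\,dz'.$$
Then
$$\sup_y\|(K\circ g)(y)\|_p\le(|K|_p+\|\rho\|_p|K|_1)\sup_y\|g(y)\|_p. \tag{2}$$
Testing the new variable against $f$ inserts the multiplier $f-\langle f,\rho\rangle$. The Markov property therefore gives
$$m_k(\zeta_t)=k!\operatorname{Sym}\int_{s_0+\dots+s_k=t}\big(T_{s_0}\circ\dots\circ T_{s_{k-1}}\circ(T_{s_k}1)\big)(y)\,ds_0\cdots ds_{k-1},$$
where the operations are performed from right to left.

Expand each of the $k+1$ kernels as $\Pi+K_s$. By (2) and Lemma 4(a), the word containing no $\Pi$ has integrated norm at most $C^{k+1}$.

Consider a word containing $j+1$ letters $\Pi$. Both $(\Pi\circ g)(y)$ and $\Pi1(y)$ are $\psi(y)$ times a fixed tensor. Cutting the word before each $\Pi$ therefore factors it into a tensor product of an initial piece, $j$ middle pieces and a final piece. A middle piece $c_n$ with $n\ge1$ variables is defined by
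$$\Pi\circ K_{s_1}\circ\dots\circ K_{s_{n-1}}\circ\psi=\psi\,c_n(s_1,\dots,s_{n-1}).$$
Because of the centring and $K_s\psi=0$,
$$c_1=0,\qquad c_2(s)(z,z')=\psi(z)K_s(z,z')\psi(z').$$

By (2) and Lemma 4(a), the norm of any piece with $n$ variables, integrated over the times of its letters $K$, is at most $C^{n+1}$. For fixed $K$-times, the times of the letters $\Pi$ have a fixed sum, so they contribute a volume of at most $t^j/j!$.

Let $A$ be $1$ or $1-A_N$, and put $a(A)=\int_0^\infty\|A^{\otimes2}c_2(s)\|_p\,ds$. Give each variable a weight $z\in(0,c]$ and sum over all words. This yields
$$\frac{z^k}{k!}\|A^{\otimes k}m_k(\zeta_t)\|_p\le C\sum_{j\ge0}\frac{t^j}{j!}\big(a(A)z^2+Cz^3\big)^j=Ce^{t(a(A)z^2+Cz^3)}.$$

For $A=1$ take $z=\sqrt{k/t}$. For $A=1-A_N$, dominated convergence gives $a(A)\le\varepsilon^2$ when $N$ is large. Take $z=\varepsilon^{-1}\sqrt{k/t}$, and choose $\delta_\varepsilon$ so small that $z\le c$ and $Cz\le\varepsilon^2$. The exponent is then at most $2k$. In both cases the claim follows from $k!\le k^k$. ∎

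### Expansion of the intersection local time

Write $\boldsymbol\mu_x=\bigotimes_i\mu_{x_i}^t$ and $\zeta^i=\ell_t^i-t\rho$. For $U\subset\{1,\dots,p\}$, let $[\zeta]_U$ be the bracket with $\zeta^i$ in the places $i\in U$ and $\rho$ elsewhere. Define
$$S=\sum_i\langle V,\zeta^i\rangle,\qquad Y=t^{-1/2}\sum_i\langle\nabla V,\zeta^i\rangle,\qquad R=M^{p-1}\sum_{|U|\ge2}t^{1-|U|}[\zeta]_U.$$
Multilinearity, the identity $V=(M\rho)^{p-1}$ and (Q1) give
$$O_t=S+R,\qquad d\mathbb P_x=e^{-\kappa t}e^{-S}\,d\boldsymbol\mu_x. \tag{3}$$
Let $R_N$ be $R$ with each $\zeta^i$ replaced by $A_N\zeta^i$. Put $\mathcal S_u=\{u\le S\le u+1\}$.

**Lemma 7.** The following bounds hold uniformly in $x$ and $u$.

(a) $\boldsymbol\mu_x(\mathcal S_u)\le Ct^{-1/2}(Q(x_1)+e^{-ct})$.

(b) For small real $f_1,\dots,f_p$,
$$\boldsymbol\mu_x\big[e^{\sum\langle f_i,\zeta^i\rangle};\mathcal S_u\big]\le Ct^{-1/2}\exp\Big\{t\sum_i\big(\tfrac12\sigma^2(f_i)+C\|f_i\|^3_\infty\big)\Big\}.$$

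(c) For every $\varepsilon>0$ there are $N_\varepsilon$ and $\delta_\varepsilon>0$ such that
$$\boldsymbol\mu_x[(R-R_N)^k;\mathcal S_u]\le Ct^{-1/2}(\varepsilon k)^k$$
for $N\ge N_\varepsilon$ and even $k$ with $2\le k\le\delta_\varepsilon t$.

(d) For bounded continuous $\varphi$, we have $\boldsymbol\mu_x[\langle\varphi,t^{-p}\mathcal I_t-\rho^p\rangle^2;\mathcal S_u]\le C_\varphi t^{-3/2}$.

*Proof.* Majorize $1_{[0,1]}$ by a nonnegative integrable function whose Fourier transform is supported in a small interval $[-\xi_0,\xi_0]$. By Fourier inversion, the left side of (b) is at most
$$C\int_{-\xi_0}^{\xi_0}\prod_ie^{-t\langle f_i,\rho\rangle}|T_t^{f_i+\mathrm i\xi V}|_1\,d\xi.$$
Lemma 4(b) now gives (b).

The same argument for a single bridge shows that the density of $\mu^t_y(\langle V,\zeta_t\rangle\in[u,u+1],\,B_t\in dz)$ is bounded, for all $u$, by
$$\bar T_t(y,z)=C\int_{-\xi_0}^{\xi_0}|T_t^{\mathrm i\xi V}(y,z)|\,d\xi,\qquad\text{where } |\bar T_t|_1\le Ct^{-1/2}. \tag{4}$$

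Split every path at time $t/2$. Suppose $X\ge0$ depends on only one half of each path, and let $X'$ be the same functional of $p$ paths of duration $t/2$. Then
$$\boldsymbol\mu_x[X;\mathcal S_u]\le Ct^{-1/2}\sup_y\Big(\bigotimes_i\mu_{y_i}^{t/2}\Big)[X']. \tag{5}$$
To see this, fix the midpoint of path 1 and everything except the unused half of that path. The event $\mathcal S_u$ confines the contribution of this half to a unit interval, so (4) applies. Then integrate out the other unused halves using $|T_{t/2}|_1\le C$.

For (a), apply (4) to the second half of path 1 and use $T_{t/2}1\le C(Q+e^{-ct})$.

For (c), telescope $R-R_N$ and split each $\zeta^i$ into its two centred halves. This gives a bounded number of terms $M^{p-1}t^{1-|U|}[\cdots]$. Each term uses at most one half of each path and has one argument carrying $1-A_N$. By (5) and Lemmas 5 and 6, its $k$-th moment on $\mathcal S_u$ is at most
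$$Ct^{-1/2}\,t^{k(1-|U|)}(C\varepsilon)^k(kt)^{k|U|/2}=Ct^{-1/2}(C\varepsilon k)^k(k/t)^{k(|U|/2-1)}.$$
The last factor is at most one. Renaming $\varepsilon$ gives (c).

For (d), expand in the same way over $|U|\ge1$, now with coefficients $t^{-|U|}$, and take $k=2$. ∎

## 4. The Gaussian limit

For $j\ge1$ put
$$s_j=\frac{\lambda_j}{1-\lambda_j},\qquad w_j=\frac{\langle e_j,Q\rangle}{\langle e_0,Q\rangle},\qquad \eta_j=\sqrt{2s_j}\,\psi\,(e_j-w_je_0).$$
We have $w_1=\dots=w_d=0$ by parity, and $\langle e_0,Q\rangle^2=(1-\theta)M$. Also $\sum s_jw_j^2<\infty$, because $\sum\lambda_j\langle e_j,Q\rangle^2=\langle Q,(1-\frac12\Delta)^{-1}Q\rangle$.

Since $-He_j=s_j^{-1}Ve_j$, solving $-Hu=(f-\langle f,\rho\rangle)\psi$ in the basis $(e_j)$ gives
$$\sigma^2(f)=\sum_{j\ge1}\langle f,\eta_j\rangle^2.$$
Let $g=(g^i_j)_{i\le p,\,j\ge1}$ be independent standard Gaussians. Then $\eta^i=\sum_jg_j^i\eta_j$ defines independent Gaussian fields with $\operatorname{Var}\langle f,\eta^i\rangle=\sigma^2(f)$. Their covariance kernel $\mathcal C=2\int_0^\infty c_2(s)\,ds$ lies in $L^p(\mathbb R^{2d})$.

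Put $u_j^i=\sqrt{s_j}\,g_j^i$ for $j\ge1$, and $u_0^i=-\sum_{j\ge1}w_ju_j^i$. Apply an orthogonal transformation in the index $i$ to obtain $v^1,\dots,v^p$ with $v^1=p^{-1/2}\sum_iu^i$. These are again independent copies of $u^1$.

The functions $\psi V$ and $\psi\,\partial_jV$ are multiples of $Ve_0$ and $Ve_j$, respectively. Hence
$$S_\infty:=\sum_i\langle V,\eta^i\rangle=\sqrt{\frac{2p}{1-\theta}}\,v_0^1,\qquad Y_\infty:=\sum_i\langle\nabla V,\eta^i\rangle=\sqrt{2(p-1)h}\,(v^1_1,\dots,v^1_d). \tag{6}$$
In particular $Y_\infty\sim N(0,h\,\mathrm{Id})$. Define the finite measure
$$\mathbb G[\,\cdot\,]=(2\pi\operatorname{Var}S_\infty)^{-1/2}\,\mathbb E[\,\cdot\mid S_\infty=0].$$

Consider the quadratic forms
$$q_N=M^{p-1}\sum_{i<l}\int\rho^{p-2}A_N\eta^i\,A_N\eta^l=\sum_{i<l}\langle g^i,\mathsf B_Ng^l\rangle.$$
Their matrices satisfy
$$\langle\mathsf B_N,\mathsf B_{N'}\rangle_{HS}=M^{2p-2}\int(\rho\otimes\rho)^{p-2}\big((A_N\otimes A_{N'})\mathcal C\big)^2.$$
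The right side converges as $N,N'\to\infty$, so $\mathsf B_N$ converges in Hilbert–Schmidt norm. The limit has entries
$$M^{p-1}\int\rho^{p-2}\eta_j\eta_k=2\sqrt{s_js_k}\,(\delta_{jk}+w_jw_k).$$
Thus $q_N$ converges, as a form on $\ell^2$ in operator norm and as a random variable in $L^2$, to
$$q=2\sum_{j\ge0}\sum_{i<l}u_j^iu_j^l=\sum_{j\ge0}\Big((p-1)(v_j^1)^2-\sum_{i\ge2}(v_j^i)^2\Big). \tag{7}$$

Both $q_N$ and the partial sums of (7) also converge in $L^2(\mathbb G)$, to the same limit. Indeed, conditioning replaces $g$ by $g-\langle g,n\rangle n$ for a unit vector $n\in\ell^2$. This changes any quadratic form by a term whose $L^2$ norm is at most a constant times its operator norm.

Put $\vartheta=2(p-1)s_{d+1}$. By (Q3), $\vartheta<1$. From (6) and (7), every deterministic $g\in\ell^2$ satisfies
$$q(g)\le\tfrac\vartheta2|g|^2+C\big(S_\infty(g)^2+|Y_\infty(g)|^2\big). \tag{8}$$

From now on, $\chi$ is a fixed continuous probability density supported in the unit ball of $\mathbb R^d$.

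**Lemma 8.** $(\|Q\|_1/M)^p\,h^d\,\mathbb G[e^q\chi(Y_\infty)]=C_*$.

*Proof.* We first record two sums. Solving $(1-\frac12\Delta+V)u=Q$ in the basis $(e_j)$ gives
$$1+2\sum_{j\ge1}\frac{w_j^2\lambda_j}{1+\lambda_j}=\frac{2J}{(1-\theta)M}. \tag{9}$$
Next, the function $u=-Q/(2p-2)-\frac12y\cdot\nabla Q$ solves $L_+u=Q$, and $\langle Q,u\rangle=-M(1-p\theta)/(2p-2)$. Expanding $u$ and separating the term $j=0$ gives
$$\sum_{j>d}\frac{w_j^2\lambda_j}{1-(2p-1)\lambda_j}=\frac1{2p-2}\Big(1-\frac{1-p\theta}{1-\theta}\Big)=\frac\theta{2(1-\theta)}. \tag{10}$$

Truncate (7) at $j=n>d$. The integral then factors into independent parts.

* The variables $v_1^1,\dots,v_d^1$ contribute $\mathbb E[e^{|Y_\infty|^2/(2h)}\chi(Y_\infty)]=(2\pi h)^{-d/2}$.
* The variables $v_j^1$ with $j>d$ contribute $\prod_{d<j\le n}(1-2(p-1)s_j)^{-1/2}$ times the density of $S_\infty$ at zero under the tilted law. Tilting changes the variance of $v^1_j$ to $\lambda_j/(1-(2p-1)\lambda_j)$. By (6) and (10), the density tends to $(1-\theta)/\sqrt{2\pi p\theta}$.
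* Each $v^i$ with $i\ge2$ contributes $\prod_{1\le j\le n}(1+2s_j)^{-1/2}$ times the tilted mean of $e^{-(v_0^i)^2}$. The tilted variances are $\lambda_j/(1+\lambda_j)$. By (9), this mean tends to $((1-\theta)M/(2J))^{1/2}$.

For $1\le j\le d$ we have $1+2s_j=p/(p-1)$. The remaining products combine to $D^{-1/2}$ in the limit.

The same calculation with the exponent multiplied by $1+c$, where $(1+c)\vartheta<1$, stays bounded in $n$. This is because the terms linear in $s_j$ cancel and $\sum s_j^2<\infty$. Uniform integrability therefore allows us to let $n\to\infty$. ∎

## 5. Two local estimates

The first estimate makes the weight $e^{-S}$ in (3) uniformly integrable.

**Lemma 9.** There are $c,\delta_0>0$ such that, for all $x$ and $0\le r\le\delta_0t$,
$$\boldsymbol\mu_x(\mathcal S_{-r-1},\ S+R\ge0,\ |Y|\le1)\le Ct^{-1/2}e^{-(1+c)r}.$$

*Proof.* By Lemma 7(a) we may assume that $r$ is large. Fix $c\in(0,1/3)$ with $(\vartheta+c)(1+3c)+2c<1$. Fix $N$ so large that $|q_N(g)-q(g)|\le\frac c2|g|^2$ on $\ell^2$, and that Lemma 7(c) holds with $\varepsilon=c/(4e)$. For small $\delta_0$, Markov's inequality with $k=2\lceil r\rceil$ gives
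$$\boldsymbol\mu_x(\mathcal S_{-r-1},\ |R-R_N|>cr)\le Ct^{-1/2}e^{-2r}. \tag{11}$$

Let $Z$ be the finite vector with entries $t^{-1/2}\langle f,\zeta^i\rangle$. Here $f$ ranges over $V,\partial_1V,\dots,\partial_dV$ and the indicators of the cubes defining $A_N$. These functions are linearly independent modulo constants, as one sees from decay and parity outside the box. So the corresponding Gaussian vector $Z_\infty$ has an invertible covariance matrix $\Sigma$. Put
$$|z|_*=|\Sigma^{-1/2}z|=\min\{|g|:Z_\infty(g)=z\}.$$

Let $r'=(1+3c)r$. Cover $\{|z|_*^2\ge2r'\}$ by a fixed finite number of half-spaces at $|\cdot|_*$-distance $(1-c/4)\sqrt{2r'}$ from the origin. Chernoff's bound and Lemma 7(b) give, for small $\delta_0$,
$$\boldsymbol\mu_x(\mathcal S_{-r-1},\ |Z|_*^2\ge2r')\le Ct^{-1/2}e^{-(1-c/4)^2r'+C_N\sqrt{\delta_0}\,r'}\le Ct^{-1/2}e^{-(1+c)r}. \tag{12}$$
The last step uses $(1-c)(1+3c)\ge1+c$.

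Now work on $\mathcal S_{-r-1}\cap\{|Y|\le1\}$, outside the events in (11) and (12). The terms of $R_N$ with $|U|=2$ equal $q_N(g)$ for any $g$ with $Z_\infty(g)=Z$. Each term with $|U|\ge3$ is at most $C_Nt^{1-|U|/2}|Z|_*^{|U|}\le C_N\sqrt{\delta_0}\,r$. Applying (8) to the minimizing $g$ gives
$$R\le(\vartheta+c)(1+3c)r+cr+C\Big(\frac{(r+1)^2}t+1\Big)+C_N\sqrt{\delta_0}\,r<r,$$
provided $\delta_0$ is small and $r$ is large. Hence $S+R<0$ there. ∎

The second estimate is a local limit theorem, proved by the Nagaev–Guivarc'h spectral method. Put $m(x)=(\|Q\|_1/M)^p\prod_iQ(x_i)$.

**Lemma 10.** Fix $x$. Let $\tau_t\to\infty$ with $\tau_t=o(t)$, and let $\Phi_t\in[0,1]$ depend on the paths up to time $\tau_t$. Suppose $\mathbb E_x^0\Phi_t\to\Phi_\infty$ along some sequence of times. Let $Z$ be any finite vector of variables $t^{-1/2}\langle f,\zeta^i\rangle$ with bounded real $f$, and let $Z_\infty$ be its Gaussian counterpart.

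Then, for every nonnegative $\varphi\in C_c(\mathbb R)$, the image of $\sqrt t\,\Phi_t\varphi(S)\boldsymbol\mu_x$ under $(S,Z,R)$ converges weakly along that sequence to
$$m(x)\,\Phi_\infty\;\varphi(s)\,ds\otimes\mathbb G\big((Z_\infty,q)\in\cdot\big).$$

*Proof.* Write $\tau=\tau_t$. By Lemma 4(b), for bounded real $f$,
$$e^{-\mathrm i(t-\tau)\langle f,\rho\rangle/\sqrt t}\,T_{t-\tau}^{\mathrm if/\sqrt t}1\to e^{-\sigma^2(f)/2}\,\Pi1\quad\text{uniformly}.$$
The same lemma bounds $\mu^\tau_y[e^{\pm\langle f,\zeta_\tau\rangle/\sqrt\tau}]$, so $\langle f,\zeta_\tau\rangle/\sqrt t\to0$ in measure. Moreover, $\psi(B_\tau)\psi(y)^{-1}\mu_y^\tau$ is the law on $[0,\tau]$ of the diffusion with drift $\nabla\log Q$. The Markov property at time $\tau$ therefore gives
$$\boldsymbol\mu_x\big[\Phi_te^{\mathrm i\sum\langle f_i,\zeta^i\rangle/\sqrt t}\big]\to m(x)\Phi_\infty\,e^{-\sum\sigma^2(f_i)/2}. \tag{13}$$

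Let $\phi(s)=(2\pi)^{-1}\int\hat\phi(\xi)e^{\mathrm i\xi s}d\xi$ be integrable, with $\hat\phi$ compactly supported. Then
$$\sqrt t\,\boldsymbol\mu_x[\Phi_t\phi(S)e^{\mathrm iw\cdot Z}]=\frac{\sqrt t}{2\pi}\int\hat\phi(\xi)\,\boldsymbol\mu_x[\Phi_te^{\mathrm i\xi S+\mathrm iw\cdot Z}]\,d\xi.$$
Apply Lemma 4 on the time interval $[\tau,t]$. By part (c), the region $|\xi|\ge\xi_0$ contributes an exponentially small amount. By part (b), the integrand is at most $C_we^{-ct\xi^2}$ for $|\xi|\le\xi_0$, if $\xi_0$ is small. Rescale $\xi$ by $\sqrt t$ and use (13). The limit is
$$m(x)\Phi_\infty\,\frac{\hat\phi(0)}{2\pi}\int\mathbb Ee^{\mathrm i\xi S_\infty+\mathrm iw\cdot Z_\infty}\,d\xi=m(x)\Phi_\infty\Big(\int\phi\Big)\,\mathbb G[e^{\mathrm iw\cdot Z_\infty}].$$

Take $\phi(s)=\phi_0(s)e^{\mathrm i\xi's}$, where $\phi_0>0$ is a sum of two Fejér kernels with no common zero. Lévy's continuity theorem gives weak convergence of $(S,Z)$ with weight $\phi_0$. Multiplying by the bounded continuous function $\varphi/\phi_0$ gives it with weight $\varphi$.

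Enlarge $Z$ to include the cubes of $A_N$. The terms of $R_N$ with $|U|\ge3$ tend to zero in measure, so the claim holds with $(R_N,q_N)$ in place of $(R,q)$. Finally let $N\to\infty$, using Lemma 7(c) with $k=2$ and the convergence $q_N\to q$ in $L^2(\mathbb G)$. ∎

## 6. Localization on the exponential scale

Let $F_0=p\,V*\rho$, and define the event
$$\mathcal N_\delta(a)=\{\|F(a+\cdot)-F_0\|_{C^2(\mathbb R^d)}\le\delta\}.$$
For $x=0$ the next lemma follows from Park's results [15]. We include a short proof for completeness.

**Lemma 11.** For each $\delta>0$ there is $c>0$ such that $\mathbb P_x(\mathcal E_t\setminus\bigcup_a\mathcal N_\delta(a))\le e^{-(\kappa+c)t}$ for large $t$.

*Proof. Step 1: smoothing.* Let $\alpha_t^\varepsilon=\int\prod_iG_\varepsilon\ell_t^i$, and put
$$\Delta_\varepsilon=\int_0^\infty\!\!\int_0^\infty e^{-s-s'}\big\|(1-G_\varepsilon)_y\,[G_s(y)G_{s'}(y'-y)]\big\|_{L^p(dy\,dy')}\,ds\,ds'.$$
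Dominated convergence gives $\Delta_\varepsilon\to0$ as $\varepsilon\to0$.

Take $k$ even in (1). Each odd variable occurs in its own pair of adjacent factors. Apply $1-G_\varepsilon$ to the odd variables first. By translation invariance, the norm of the result is the product of the norms of the pairs. Each even variable then costs a factor of at most $2$. Thus
$$\|m_k((1-G_\varepsilon)\ell_t)\|_p\le k!\,e^t(2\Delta_\varepsilon)^{k/2}.$$
Telescoping, Lemma 5 and Markov's inequality with $k=2\lceil t\rceil$ give, for every $c'>0$ and all sufficiently small $\varepsilon$,
$$\mathbb P_x(|\alpha_t-\alpha_t^\varepsilon|>c't^p)\le(C\sqrt{\Delta_\varepsilon}/c')^k\le e^{-(\kappa+1)t}. \tag{14}$$

*Step 2: the individual profiles.* We use the theorem of Mukherjee and Varadhan [14]. Let $\widetilde{\mathcal X}$ consist of the at most countable collections $\xi=\{f_j\}$ of translation orbits of measures with total mass at most one. Convergence means convergence of $\sum_j\int\phi\,df_j^{\otimes k}$ for all $k\ge2$ and all continuous translation-invariant $\phi$ that vanish as the diameter of their arguments tends to infinity. This space is compact and metrizable. The orbit of $L_t$ satisfies an LDP in it, with lower semicontinuous rate $\tilde I(\xi)=\sum_jI(f_j)$.

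If orbits of probability measures converge to $\{\rho\}$, then suitable translates converge weakly to $\rho$. Indeed, the test functions with $k=2$ give tightness after translation, and any weak limit has the orbit of $\rho$.

Put $n(\xi)=(\sum\|f_j\|_p^p)^{1/p}$ and $n_\varepsilon(\xi)=(\sum\|G_\varepsilon f_j\|_p^p)^{1/p}$. Then $n_\varepsilon$ is continuous and $n_\varepsilon\le n$. Interpolate between the bound $\|f-G_\varepsilon f\|_1\le C\sqrt\varepsilon\,\|\sqrt f\|_{H^1}^2$ and the Sobolev bound $\|f\|_{p+1}\le C\|\sqrt f\|^2_{H^1}$. This gives $n-n_\varepsilon\le C\varepsilon^c(1+\tilde I)$. Hence $n$ is continuous on the level sets of $\tilde I$.

By (Q2) and Hölder's inequality,
$$n(\xi)\le\sum_j\|f_j\|_p\le b^{1/p}(p\tilde I(\xi)/\kappa)^\theta.$$
By the arithmetic–geometric mean inequality and the equality cases, the conditions $\sum_i\tilde I(\xi^i)\le\kappa$ and $\prod_in(\xi^i)\ge b$ force $\xi^i=\{\rho\}$ for all $i$.

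Let $\mathcal U$ be an open neighbourhood of $\{\rho\}$. By compactness there is $c'>0$ such that $\sum\tilde I(\xi^i)\le\kappa+c'$ and $\prod n(\xi^i)\ge b-c'$ imply $\xi^i\in\mathcal U$ for all $i$. We have $t^{-p}\alpha^\varepsilon_t\le\prod_i n_\varepsilon(L_t^i)$. Apply (14), and the LDP upper bound to the closed set $\{\prod n_\varepsilon\ge b-c'\}\setminus\mathcal U^p$. It follows that on $\mathcal E_t$ all $p$ orbits lie in $\mathcal U$, apart from an event of probability at most $e^{-(\kappa+c)t}$.

*Step 3: alignment.* Given a small $c'>0$, fix $\varepsilon$ such that (14) holds and $\|G_\varepsilon\rho-\rho\|_p\le c'$. If $\mathcal U$ is small enough, there are $a_i$ such that $L_t^i$ is within $c'$ of $\rho(\cdot-a_i)$ in the bounded Lipschitz metric, and $\|G_\varepsilon L_t^i-G_\varepsilon\rho(\cdot-a_i)\|_p\le c'$. On $\mathcal E_t$, outside the exceptional events, we then have
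$$\int\prod_i\rho(y-a_i)\,dy\ge b-Cc'.$$
The left side is a continuous function of the differences $a_i-a_1$ and vanishes at infinity. By Hölder's inequality it is less than $b$ unless all $a_i$ agree. So these differences are small when $c'$ is small. Since $V$ has bounded derivatives, $\mathcal N_\delta(a_1)$ then holds. ∎

## 7. Proofs of the main results

### The collective coordinate

By Hölder's inequality, $F_0$ has its unique maximum at $0$. It vanishes at infinity, and $\nabla^2F_0(0)=-h\,\mathrm{Id}$.

We can therefore fix $r_1>0$ and a small $\delta\le\delta_0$ such that the following hold on $\mathcal N_\delta(a)$. First, $\nabla^2F\le-\frac h2\mathrm{Id}$ on the ball $B(a,r_1)$. Second, this ball contains every maximizer of $F$, and every $a'$ for which $\mathcal N_\delta(a')$ holds. Define
$$W_t=t^{d/2}\int_{\mathbb R^d}1_{\mathcal N_\delta(a)}\,\chi\big(-\sqrt t\,\nabla F(a)\big)\,|\det\nabla^2F(a)|\,da.$$
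The map $\nabla F$ is injective on that ball, so a change of variables gives $0\le W_t\le1$. Wherever the integrand is nonzero, $|\hat a_t-a|\le2/(h\sqrt t)$.

For sufficiently small $\delta'$, the event $\bigcup_a\mathcal N_{\delta'}(a)$ implies $\mathcal N_{\delta/2}(\hat a_t)$. Then $\mathcal N_\delta(a)$ holds on a ball of fixed radius about $\hat a_t$. By strong concavity, the image of this ball under $\nabla F$ contains a fixed ball about $0$. Hence $W_t=1$ on this event for large $t$. Lemma 11 now gives
$$0\le\mathbb E_x[1-W_t;\mathcal E_t]\le e^{-(\kappa+c)t}. \tag{15}$$

The part of $W_t$ coming from $|a|>t^2$ vanishes unless some path reaches distance $t^2-C$ from the origin. This has probability $O(e^{-ct^3})$, so we may discard that part.

### Proof of Theorems 1 and 2

We may assume $\tau_t\to\infty$. Let $\Phi_t\in[0,1]$ be any functionals of the paths up to time $\tau_t$. Let $f$ be bounded and continuous on $\mathbb R^d\times\mathbb R$.

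For each $a$, translate the paths by $-a$ and apply (3). Note that $-\sqrt t\,\nabla F(0)=Y$. Together with (15), this gives
$$t^{-(d-1)/2}e^{\kappa t}\,\mathbb E_x[\Phi_tf(\hat a_t,O_t);\mathcal E_t]=\int_{|a|\le t^2}\mathcal J_t(a)\,da+o(1),$$
where
$$\mathcal J_t(a)=\sqrt t\,\boldsymbol\mu_{x-a}\Big[\Phi_t(B+a)\,f(a+\hat a_t,S+R)\,e^{-S}1_{\{S+R\ge0\}}\,\chi(Y)\,|\det\nabla^2F(0)|\,1_{\mathcal N_\delta(0)}\Big].$$

*Domination.* On $\mathcal N_\delta(0)$ the determinant is bounded, and $|S|=t|F(0)-F_0(0)|\le\delta t$. Put $\epsilon_t(a)=Q(x_1-a)+e^{-ct}$.

For an integer $r\ge0$, Lemma 7(a) bounds the contribution of $\mathcal S_r$ to $|\mathcal J_t(a)|$ by $Ce^{-r}\epsilon_t(a)$. Lemmas 7(a) and 9 bound the contribution of $\mathcal S_{-r-1}$ by
$$Ce^r\min\{e^{-(1+c)r},\epsilon_t(a)\}\le Ce^{-c'r}\epsilon_t(a)^{c'}$$
for some $c'>0$. Thus large values of $|S|$ contribute uniformly little, and
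$$|\mathcal J_t(a)|\le CQ(x_1-a)^{c}+Ce^{-ct}. \tag{16}$$

*The limit for fixed $a$.* Pass to a subsequence along which $\mathbb E_x^a\Phi_t$ converges, and apply Lemma 10. Under $\sqrt t\,\boldsymbol\mu_{x-a}$ restricted to a bounded range of $S$, that lemma with $\Phi_t=1$ shows that $L_t^i\to\rho$ weakly, in measure. Consequently, in measure,
$$1_{\mathcal N_\delta(0)}\to1,\qquad|\det\nabla^2F(0)|\to h^d,\qquad\hat a_t\to0.$$
The set $\{s+q=0\}$ is null for $ds\otimes\mathbb G$, and
$$\int e^{-s}1_{\{s+q\ge0\}}f(a,s+q)\,ds=e^q\int_0^\infty e^{-u}f(a,u)\,du.$$
Lemmas 8 and 10 therefore give
$$\mathcal J_t(a)=C_*\prod_iQ(x_i-a)\;\mathbb E^a_x\Phi_t\int_0^\infty e^{-u}f(a,u)\,du+o(1).$$
Every sequence has such a subsequence, so this holds as $t\to\infty$.

*Conclusion.* The last term of (16) has vanishing integral over $|a|\le t^2$. Dominated convergence yields
$$\frac{\mathbb E_x[\Phi_tf(\hat a_t,O_t);\mathcal E_t]}{C_*\Psi(x)\,t^{(d-1)/2}e^{-\kappa t}}=\int\pi_x(da)\,\mathbb E_x^a\Phi_t\int_0^\infty e^{-u}f(a,u)\,du+o(1). \tag{17}$$

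Taking $\Phi_t=f=1$ proves Theorem 1. Its second form follows because $\alpha_t$ has the law of $t^{p(1-\theta)}\alpha_1$ under $\mathbb P_0$.

Taking $f=1$ proves Theorem 2(1), since the $\Phi_t$ were arbitrary. Taking $\Phi_t=1$ gives the joint limit of $(\hat a_t,O_t)$.

Finally, in the fixed-$a$ argument we also have $t^{-p}\mathcal I_t\to\rho^p$ weakly, in measure, by Lemma 7(d). Consider the event that the measures $L^i_t$ and $t^{-p}\mathcal I_t$, recentred at $\hat a_t$, lie in given weak neighbourhoods of $\rho$ and $\rho^p$. Inserting its indicator changes neither (16) nor the limit of $\mathcal J_t(a)$. Its conditional probability therefore tends to one. This proves Theorem 2(2). ∎

### Proof of Corollary 3

Put $\Omega_t=(\alpha_t/(bt^p))^{1/(p\theta)}$ and $\phi(\omega)=\beta b^\gamma\omega^\nu$. The Gibbs weight is $e^{t\phi(\Omega_t)}$. The scaling $B\mapsto\sqrt\omega\,B_{\cdot/\omega}$ maps $\{\Omega_t\ge\omega\}$ to $\mathcal E_{\omega t}$. Hence
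$$\mathcal Z_t=1+\int_0^\infty t\phi'(\omega)\,e^{t\phi(\omega)}\,\mathbb P_0(\mathcal E_{\omega t})\,d\omega. \tag{18}$$
Theorem 1 gives the asymptotics of the last factor, and also the global bound $\mathbb P_0(\mathcal E_s)\le C(1+s)e^{-\kappa s}$.

Suppose $\nu<1$. The function $\phi(\omega)-\kappa\omega$ has its unique maximum at $\omega_*$, where
$$\phi(\omega_*)=\kappa\omega_*/\nu,\qquad\phi'(\omega_*)=\kappa,\qquad\phi''(\omega_*)=-\kappa(1-\nu)/\omega_*.$$
The one-dimensional Laplace method gives the formula for $\mathcal Z_t$.

The identity behind (18) also expresses $\widehat{\mathbb P}_t$ as a mixture of the laws $\mathbb P_0(\cdot\mid\Omega_t\ge\omega)$, and the mixing measure concentrates at $\omega_*$. Fix $\tau<\infty$. By Theorem 2(1), uniformly for $\omega$ near $\omega_*$, these laws are close in total variation on $[0,\tau]$ to the law of $\omega^{-1/2}X_{\omega\,\cdot}$ with $X\sim\mathbb P_0^\infty$. The density of the latter with respect to Wiener measure is
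$$\frac1{\Psi(0)}\int\prod_i\Big(Q(\sqrt\omega B^i_\tau-a)\,e^{\omega\int_0^\tau(V(\sqrt\omega B_s^i-a)-1)\,ds}\Big)\,da.$$
This is continuous in $\omega$, so Scheffé's lemma completes the proof of part 1.

If $\nu=1$, then (18) becomes
$$\mathcal Z_t=1+\beta b^\gamma\int_0^\infty e^{\beta b^\gamma s}\,\mathbb P_0(\mathcal E_s)\,ds.$$
Inserting Theorem 1 proves part 2. ∎
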